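\documentclass[12pt,twoside,english]{article}
\usepackage{amssymb,amsmath,babel}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\CVD}{\hfill$\square$\medskip}

\title{On multiplicity one for\\ Drinfeld modular forms}
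\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction.}

This paper answers, in odd characteristic, two questions on Drinfeld modular forms for $\GL_2(\FF_q[\theta])$.
\begin{enumerate}
\item Does the space of forms of a given weight have a basis of {\em Hecke eigenforms}?
\item Is an eigenform determined, up to a scalar, by its {\em weight} and its {\em eigenvalues}?
\end{enumerate}
Both answers are positive. The proof is constructive, and it describes all the systems of eigenvalues.

\subsection{The classical framework.}

For $\SL_2(\ZZ)$ both facts have short proofs. The Hecke operators are self-adjoint for the Petersson product, so they can be diagonalised. The $n$-th Fourier coefficient of an eigenform is its $n$-th eigenvalue times its first coefficient, so the eigenvalues determine the form.

Neither argument survives in positive characteristic. There is no Petersson product. The coefficients of a Drinfeld modular form are indexed by integers while the Hecke operators are indexed by polynomials, and no general formula recovers the coefficients from the eigenvalues.

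\subsection{The drinfeldian framework: results.}

Let $q=p^e$, $A=\FF_q[\theta]$, $K=\FF_q(\theta)$ and $K_\infty=\FF_q((1/\theta))$. Let $C$ be the completion of an algebraic closure of $K_\infty$, and $\Omega=C\setminus K_\infty$. We use Gekeler's forms $g$, $h$, $\Delta=-h^{q-1}$ \cite{Ge}, and we write $u$ for the parameter at infinity. We denote by $M_w$ the direct sum, over all types, of the spaces of modular forms of weight $w$ for $\GL_2(A)$, and by $S_w$ its cuspidal part. For $P\in A$ monic and irreducible we put
$$(T_Pf)(z)=P^{w-1}f(Pz)+P^{-1}\sum_{\deg b<\deg P}f\Big(\frac{z+b}{P}\Big).$$
These commuting operators are $P^{-1}$ times those of \cite{Ge}.

The weight cannot be omitted from the second question, because $g$ and $\Delta$ have the same eigenvalues. Bosser and Pellarin \cite{BP} drew attention to the erratic behaviour of eigenforms, and constructed new ones by hyperdifferentiation. The second question is due to Gekeler (see \cite[Section 2]{Pet}). It was answered in low weight by Armana \cite{Ar}, and among forms with an $A$-expansion by Petrov \cite{Pet}. As for the first, Li and Meemark \cite{LM} found non-diagonalisable Hecke operators in higher level. The diagonalisability of $T_\theta$ for odd $q$ is part of a conjecture of Bandini and Valentino \cite{BV}.

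General results on the eigenvalues include the following. They are values of algebraic Hecke characters (B\"ockle \cite{Bo}), there are formulas for their sums (de Vries \cite{dV}), and their $\theta$-adic valuations are integers when $q$ is odd (Hattori \cite{Ha}). None of these results separates the eigenforms.

\subsubsection{First part: multiplicity one.}

From now on $p$ is odd.

\begin{Theorem}\label{main}
For every $w$, the space $M_w$ has a basis of common eigenforms of the operators $T_P$. No two elements of this basis have the same system of eigenvalues.
\end{Theorem}

Equivalently, the $K$-algebra generated by the $T_P$ on $M_w$ is \'etale of dimension $\dim_CM_w$. In particular all the eigenvalues are separable over $K$.

\subsubsection{Second part: the eigenvalues.}

For a monic polynomial $Q(t)$ over a field containing $\FF_q$, put
$$\lambda_Q(P)=\prod_{Q(\alpha)=0}P(\alpha),$$
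the roots being counted with multiplicity. In Section \ref{paths} we attach to an integer $\kappa\geq0$ a finite set of {\em paths}, defined by elementary rules from the digits of $\kappa$ in base $p$. Hensel's lemma then attaches to each path $\pi$ a monic polynomial $Q_\pi$ with coefficients algebraic over $K$. Let $L_\kappa$ be the simple representation of the algebraic group $\GL_2$ with highest weight $(\kappa,0)$.

\begin{Theorem}\label{spectrum}
Let $w\geq2$. The systems of eigenvalues occurring in $S_w$ are the maps
$$P\longmapsto P^\nu\lambda_{Q_\pi}(P),$$
where $L_\kappa\otimes\det^\nu$ runs through the composition factors of $\mathrm{Sym}^{w-2}$ and $\pi$ runs through the paths of weight $\kappa$. They are pairwise distinct, and each occurs exactly once.
\end{Theorem}

\subsubsection{Third part: modular tools.}

To show that these systems do occur, we use the following notion.

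\begin{Definition}{\em
Three monic polynomials $U,Q,R$ in $t$ form a {\em step}, written $U\xrightarrow{Q}R$, if $\deg U=2\deg Q+p\deg R+p-1$ and
\begin{equation}\label{step}
\frac{U}{Q^2}=\Big(\frac ZQ\Big)'+t^{p-1}R(t^p)
\end{equation}
for some polynomial $Z$ of degree $\leq\deg U-\deg Q$.}
\end{Definition}

For $t_1,\ldots,t_\kappa$ in a field $\Bbbk\supset\FF_q$ and $W=\prod(t-t_i)$, let $V_W$ be the space $(\Bbbk^2)^{\otimes\kappa}$. A matrix $\gamma$ with entries in $A$ acts on it as $\gamma(t_1)\otimes\cdots\otimes\gamma(t_\kappa)$. We write $\cS(V_W)$ for the Hecke module of harmonic cocycles with values in $V_W$ (Section \ref{cocycles}).

\begin{Theorem}\label{modularity}
Let $U_0\xrightarrow{Q_0}U_1\xrightarrow{Q_1}\cdots\xrightarrow{Q_{e-1}}U_e$ be a chain of $e$ steps over an algebraically closed field containing $\FF_q$. Suppose that $U_0=WU_e$, and put $Q=\prod_\sigma Q_\sigma(t^{p^\sigma})$. Then $\lambda_Q$ is a system of eigenvalues of $\cS(V_W)$.
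\end{Theorem}

Section \ref{multone} deduces Theorems \ref{main} and \ref{spectrum} by counting: there are as many paths as the dimension requires, and they give distinct systems. Section \ref{solving} constructs the polynomials $Q_\pi$. Section \ref{tools} proves Theorem \ref{modularity}.

\subsubsection{Final remarks.}

Theorem \ref{main} is false for $q=2$. In that case $T_\theta$ acts on the span of $g^3h^2$ and $h^3$ with characteristic polynomial $X^2+\theta^3+\theta^5+\theta^6$, which is irreducible and inseparable over $K$. We do not treat the second question for even $q$. Nor do we claim that an individual $T_P$ has simple spectrum.

Several ideas are borrowed. The filtration of $S_w$ by composition factors is due to B\"ockle, Gr\"af and Perkins \cite{BGP}. When $Q$ has simple roots, the absence of residues in (\ref{step}) is the system of Bethe equations of the Gaudin model, and the vector $\iota(1)$ of Lemma \ref{iota} is the usual Bethe vector; see \cite{FFR}, and \cite{Va} for characteristic $p$. The elements $B_m$ in the proof of that lemma were suggested by the operators of Fabricius and McCoy \cite{FM}. The degeneration in Section \ref{solving} is in the spirit of Mochizuki's work on nilpotent indigenous bundles \cite{Mo}. The congruence at the end of Section \ref{tools} is a form of the Eichler--Shimura relation used in \cite{Bo}. What we need from these ideas is proved below.

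\section{Paths and multiplicity one.\label{multone}}

Throughout, $\cC$ is the linear Cartier operator on rational differentials,
$$\cC\Big(\sum a_it^i\frac{dt}t\Big)=\sum a_{pi}t^i\frac{dt}t.$$
It kills exact differentials and satisfies $\cC(F(t^p)\omega)=F(t)\cC(\omega)$. A step gives $\cC(UQ^{-2}dt)=R\,dt$.

We fix an algebraic closure $\KK$ of $\Fb((\theta))$, with the valuation $v$ such that $v(\theta)=1$. The modules below are defined over $K$, so their eigenvalues can be studied over $\KK$ instead of $C$.

\subsection{Harmonic cocycles.\label{cocycles}}

Let $\Gamma=\SL_2(A)$. Let $V$ be a finite-dimensional representation, over a field containing $\FF_q$, of the monoid of $2\times 2$ matrices over $A$ with monic determinant. We denote by $\cS(V)$ the space of finitely additive $V$-valued measures $\mu$ on $\mathbb P^1(K_\infty)$, of total mass zero, with $\mu(\gamma D)=\gamma\mu(D)$ for $\gamma\in\Gamma$. These are the $\Gamma$-equivariant harmonic cocycles on the Bruhat--Tits tree. The Hecke operators are
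\begin{equation}\label{hecke}
(T_P\mu)(D)=\sum_\beta(P\beta^{-1})\,\mu(\beta D),
\end{equation}
where $\beta$ runs through $\sm P001$ and the $\sm1b0P$ with $b$ modulo $P$.

We use Teitelbaum's theorem (\cite{Te}, see also \cite[Section 1]{BGP}). For a congruence subgroup and $w\geq2$, taking the residues of $f(z)\binom z1^{\otimes(w-2)}dz$ is an isomorphism from the cusp forms of weight $w$ onto the equivariant harmonic cocycles with values in the symmetric tensors of $(C^2)^{\otimes(w-2)}$. For $\Gamma$ the space of cusp forms is $S_w$, and $T_P$ corresponds to (\ref{hecke}).

Let $\mathrm{st}$ be the Steinberg module of $\SL_2(\FF_q)$. It is simple and projective.

\begin{Lemma}\label{steinberg}
\begin{enumerate}
\item We have $\cS(V)\simeq\mathrm{Hom}_{\SL_2(\FF_q)}(\mathrm{st},V)$. Hence $\cS$ is exact, and $\dim\cS(V)$ is the multiplicity of $\mathrm{st}$ in $V$.
\item In a fixed basis, the matrix of $T_P$ on $\cS(V_W)$ has entries in $\FF_q[t_1,\ldots,t_\kappa]$. It is invertible if $W=(t-x)^\kappa$ with $x\in\FF_q$ and $P(x)\neq0$.
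\end{enumerate}
\end{Lemma}

\noindent\emph{Proof.} Let $\cO=\FF_q[[1/\theta]]$. The discs $\theta^i\cO$, $i\geq0$, are the edges of a half-line which is a fundamental domain for $\Gamma$ \cite[II.1.6]{Se}. For $i\geq1$, the stabiliser of $\theta^i\cO$ permutes transitively the $q$ discs $b\theta^i+\theta^{i-1}\cO$, $b\in\FF_q$. So additivity determines $\mu(\theta^i\cO)$ from $\mu(\theta^{i-1}\cO)$ and imposes nothing more. The remaining conditions say that $\mu(\cO)$ is fixed by the upper triangular subgroup of $\SL_2(\FF_q)$, and that its $q+1$ translates have sum zero. This proves 1 and the first assertion of 2.

For the last assertion, which is close to results of \cite{JP,dV}, take in (\ref{hecke}) the representatives $b=(\theta-x)b'$ with $\deg b'<\deg P$. The discs $b+\cO$ partition $P\cO$, and the matrices $\sm1b01$ act trivially. Hence $\mu(P\cO)=0$ and $(T_P\mu)(\cO)=\diag(P(x),1)\mu(\cO)$.\CVD

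\subsection{The paths of weight $\kappa$.\label{paths}}

Write $\kappa=\sum k_ip^i$ with $0\leq k_i<p$. We consider $e$ copies of the half-line $x>0$, called {\em tracks} and indexed by $\sigma\in\ZZ/e\ZZ$. For each $i$ with $k_i\neq0$ we place an {\em event} of {\em multiplicity} $k_i$ on the track $i\bmod e$, at the abscissa $p^i$. Each track has a {\em state} in $\{0,\ldots,p-1\}$, which is $0$ at the start.

The events are treated in increasing order of abscissa. At an event of multiplicity $k$, the state $c$ of its track is replaced by a state $c'$, by one of the following {\em moves}.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
move & conditions & parity\\
\hline
departure & $c=0$, \ $c'\leq k$ & $c'\equiv k$\\
continuation & $c>0$, \ $|c-c'|\leq k<c+c'<2p-k$ & $c+c'\equiv k$\\
return, with a sign $\pm$ & $c>0$, \ $c+c'\leq k$ & $c+c'\equiv k$\\
crossing & $c>0$, \ $p-c+c'\leq k$ & $p-c+c'\equiv k$\\
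\hline
\end{tabular}
\end{center}
A move at $x_0$ which is not a continuation and has $c'>0$ opens an {\em excursion}. The next return or crossing on that track, say at $x_1$, closes it. Write $c(x)$ for the state of the track at $x$. A crossing on the track $\sigma$ {\em creates} a new event of multiplicity $1$ on the track $\sigma+1$, at the abscissa
\begin{equation}\label{sharp}
x^\sharp=px_1-\int_{x_0}^{x_1}c(x)\,dx.
\end{equation}

\begin{Definition}{\em
A {\em path of weight $\kappa$} is a sequence of moves which treats all the events, initial or created, and leaves every track in the state $p-1$.}
\end{Definition}

\begin{Lemma}\label{collisions}
The procedure terminates, and the abscissas of the events are distinct integers. In (\ref{sharp}) we have $x^\sharp>x_1$ and $px_0<x^\sharp<px_1$. Moreover, $x^\sharp/p$ is neither a power of $p$ nor the abscissa of an event on the track $\sigma$.
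\end{Lemma}

\noindent\emph{Proof.} The inequalities follow from $1\leq c(x)\leq p-1$ on the excursion. The sum of the states and of the untreated multiplicities never increases, and it drops at each crossing. So the procedure terminates.

Call an event {\em active} if it is untreated or belongs to an excursion which is still open. We claim that the abscissas of the active events have distinct $p$-adic valuations $v_p$. This holds at the start. At a crossing, (\ref{sharp}) reads $x^\sharp=\sum\epsilon_xx$, where $x$ runs through the events of the excursion, $|\epsilon_x|<p$ and $\epsilon_{x_0}\neq0$. Therefore
$$v_p(x^\sharp)=\min\{v_p(x):\epsilon_x\neq0\}.$$
All the events of the excursion become inactive, except $x_1$ when it opens a new excursion. In that case its multiplicity is at least $2$, so $x_1$ is an initial event $p^i>x_0$, and $v_p(x_0)<v_p(x_1)$. Thus the minimum is always attained at an event which becomes inactive, and the claim persists. As created events lie beyond the treated ones, all the abscissas are distinct.

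Finally, $x^\sharp/p$ lies strictly between $x_0$ and $x_1$. It is not a power of $p$, because $v_p(x^\sharp)\leq v_p(x_0)$. It is not a created event $x$ of the excursion, because then $\epsilon_x=\pm1$ and $v_p(x^\sharp)\leq v_p(x)$.\CVD

We let matrices over $A$ act on $L_\kappa$ through the inclusion $A\subset\KK$.

\begin{Proposition}\label{count}
The number of paths of weight $\kappa$ is $\dim\cS(L_\kappa)$.
\end{Proposition}

\noindent\emph{Proof.} For a virtual character $F(X)$ of the algebraic group $\SL_2$, let $\mathfrak m(F)$ be the multiplicity of $\mathrm{st}$ in its restriction to $\SL_2(\FF_q)$. It does not change if $X$ is replaced by $X^q$ in a factor of $F$. Put $\chi_k=X^k+X^{k-2}+\cdots+X^{-k}$, $o_0=1$, and $o_c=X^c+X^{-c}$ for $c>0$. To a stage of the procedure, with states $c_\sigma$, attach
$$F=\prod_{\sigma=0}^{e-1}\Big(o_{c_\sigma}(X^{p^\sigma})\prod\chi_k(X^{p^\sigma})\Big),$$
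where the inner product is over the untreated events of the track $\sigma$. By Steinberg's tensor product theorem and Lemma \ref{steinberg}, $\mathfrak m(F)=\dim\cS(L_\kappa)$ at the start.

We have $o_0\chi_k=\sum o_{c'}$, summed over the departures. For $c>0$, the product $o_c\chi_k$ is the sum of $X^d+X^{-d}$ over $d=c-k,c-k+2,\ldots,c+k$. The terms with $d\leq k-c$ add up to $2\chi_{k-c}$. Those with $d\geq2p-c-k$ add up to $\chi_1(X^p)\chi_{c+k-p}$. (Either range may be empty.) Hence
$$o_c\chi_k=\sum_{\text{continuations}}o_{c'}+\sum_{\text{signed returns}}o_{c'}+\sum_{\text{crossings}}o_{c'}\,\chi_1(X^p).$$
So $\mathfrak m(F)$ is the sum of its values at the possible next stages.

At the end, $F$ has highest term $X^d$ with $d=\sum c_\sigma p^\sigma\leq q-1$. The modules $L_0,\ldots,L_{q-1}$ restrict to the distinct simple modules of $\SL_2(\FF_q)$, and the last one restricts to $\mathrm{st}$. So $\mathfrak m(F)=1$ if all the $c_\sigma$ equal $p-1$, and $\mathfrak m(F)=0$ otherwise.\CVD

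\subsection{The system of eigenvalues attached to a path.}

Put $W_\sigma=\prod_{i\equiv\sigma\bmod e}(t-\theta^{p^i})^{k_i}$. The next proposition is proved in Section \ref{solving}.

\begin{Proposition}\label{existence}
To each path $\pi$ of weight $\kappa$ one can attach monic polynomials $Q_\sigma,r_\sigma\in\KK[t]$, $\sigma\in\ZZ/e\ZZ$, with the following properties. Put $Q_\pi=\prod_{\sigma=0}^{e-1}Q_\sigma(t^{p^\sigma})$.
\begin{enumerate}
\item There are steps $W_\sigma r_\sigma\xrightarrow{Q_\sigma}r_{\sigma+1}$.
\item All the roots are algebraic over $K$, non-zero, and of positive valuation. The roots of $r_\sigma$ are simple, and their valuations are the abscissas of the created events of the track $\sigma$.
\item If $W_\sigma r_\sigma$ has order $k\geq0$ at a point, then $Q_\sigma$ has order $0$ or $k+1$ there.
\item The path is determined by $\kappa$ and the polynomials $Q_\sigma,r_\sigma$.
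\item We have $2v(Q_\pi(0))<\kappa$.
\end{enumerate}
\end{Proposition}

For $0\leq\sigma\leq e$, let
$$G_\sigma=\prod_{i\geq\sigma,\ i\equiv\sigma\bmod e}(t-\theta^{p^i})^{\lfloor\kappa/p^i\rfloor},\qquad U_\sigma=G_\sigma r_\sigma.$$
Then $G_\sigma(t)=W_\sigma(t)G_{\sigma+1}(t^p)$ for $\sigma<e$, and $G_0=(t-\theta)^\kappa G_e$. Multiplying (\ref{step}) by $G_{\sigma+1}(t^p)$, we obtain a chain
\begin{equation}\label{chain}
U_0\xrightarrow{Q_0}\cdots\xrightarrow{Q_{e-1}}U_e,\qquad U_0=(t-\theta)^\kappa U_e.
\end{equation}

\begin{Proposition}\label{separation}
The map $P\mapsto P^\kappa\lambda_{Q_\pi}(P)^{-2}$ determines both $\kappa$ and $\pi$.
\end{Proposition}

\noindent\emph{Proof.} Put
$$\varphi_\sigma=\frac{W_\sigma r_\sigma}{Q_\sigma^2\,r_{\sigma+1}(t^p)},\qquad
\Phi=\prod_{\sigma=0}^{e-1}\varphi_\sigma(t^{p^\sigma})=\frac{(t-\theta)^\kappa}{Q_\pi^2}\,\frac{U_e(t)}{U_e(t^q)}.$$
We have $\cC(\varphi_\sigma dt)=dt$, hence $\cC^e(\Phi\,dt)=dt$. Extend the notation $\lambda_F$ multiplicatively to quotients $F$ of monic polynomials. Since $P(y)^q=P(y^q)$, the functions $F(t)$ and $F(t^q)$ give the same map. So the map in the statement is $\lambda_\Phi$. Suppose that a second path gives the same map, and mark its data with a tilde.

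\medskip\noindent\emph{First step: $\widetilde\Phi=\Phi\cdot\rho(t)/\rho(t^q)$ for some $\rho$.} Multiplying $\widetilde\Phi/\Phi$ by powers of functions $(t-y^q)/(t-y)^q$, we reduce it to $\prod(t-y_i)^{m_i}$, where the $y_i^{q^m}$, $m\geq0$, are all distinct. The ring homomorphisms $a\mapsto a(y_i)^{p^m}$ from $A$ to $\KK$ are then distinct, so they are linearly independent. By Artin's theorem on additive characters \cite[VI.12]{La}, the maps $a\mapsto a(y_i)$ are algebraically independent. But $\prod a(y_i)^{(q-1)m_i}=1$ for all $a\neq0$, so all the $m_i$ vanish. This gives $\rho$ as a quotient of monic polynomials whose roots have positive valuation.

\medskip\noindent\emph{Second step: $\rho=1$.} From $\cC^e(\widetilde\Phi\,dt)=dt$ we get $\cC^e(\Phi\rho\,dt)=\rho\,dt$. Expand in powers of $1/t$; the coefficients are integral and tend to zero. Modulo the maximal ideal we have $\Phi\equiv t^{q-1}$ and $\rho\equiv t^m$, and the equation forces $m=0$. The series $\rho-1$ satisfies the same linear equation. If it were non-zero, we could rescale it and reduce it to a non-zero polynomial $\sum_{i\geq1}\rho_it^{-i}$ with $\rho_{qi}=\rho_i$ for all $i$. This is impossible.

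So $\widetilde\Phi=\Phi$. Since $\cC^\sigma(\Phi\,dt)=\prod_{i=\sigma}^{e-1}\varphi_i(t^{p^{i-\sigma}})\,dt$, we get $\widetilde\varphi_\sigma=\varphi_\sigma$ for all $\sigma$.

\medskip\noindent\emph{Third step: recovering the path.} Suppose that $\widetilde r_{\sigma+1}\neq r_{\sigma+1}$ for some $\sigma$. Choose $\sigma$, and a root $\beta$ of exactly one of these two polynomials, with $v(\beta)$ minimal. Say $r_{\sigma+1}(\beta)=0$, and put $y=\beta^{1/p}$. By Lemma \ref{collisions}, none of $W_\sigma$, $\widetilde W_\sigma$, $r_\sigma$ vanishes at $y$. By minimality, neither does $\widetilde r_\sigma$. So $\varphi_\sigma$ has odd order at $y$ and $\widetilde\varphi_\sigma$ has even order, a contradiction.

Thus $\widetilde r_\sigma=r_\sigma$ for all $\sigma$, and $W_\sigma r_\sigma Q_\sigma^{-2}$ is the same for both paths. By property 3 its order at any point is $k$ or $-k-2$, and this determines $k$. We recover $W_\sigma$, hence $\kappa$ and $Q_\sigma$. Property 4 then gives the path.\CVD

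\subsection{Proof of Theorems \ref{main} and \ref{spectrum}.}

We show by induction on $\kappa$ that the systems occurring in $\cS(L_\kappa)$ are the $\lambda_{Q_\pi}$ with $\pi$ of weight $\kappa$, each exactly once.

Let $\pi$ be a path of weight $\kappa$. By (\ref{chain}) and Theorem \ref{modularity}, $\lambda_{Q_\pi}$ occurs in $\cS((\KK^2)^{\otimes\kappa})$. By exactness, it occurs in $\cS(L_{\kappa-2\nu}\otimes\det^\nu)$ for some $\nu\geq0$. The twist by $\det^\nu$ multiplies $T_P$ by $P^\nu$. If $\nu>0$, the induction hypothesis gives $\lambda_{Q_\pi}(P)=P^\nu\lambda_{Q_{\pi'}}(P)$ for a path $\pi'$ of weight $\kappa-2\nu$. This contradicts Proposition \ref{separation}. So $\lambda_{Q_\pi}$ occurs in $\cS(L_\kappa)$. These systems are distinct by Proposition \ref{separation}, and by Proposition \ref{count} their number is the dimension of the space. This completes the induction.

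The symmetric tensors of degree $w-2$ have the same character as $\mathrm{Sym}^{w-2}$, whose weights have multiplicity one. So the composition factors $L_\kappa\otimes\det^\nu$, with $\kappa+2\nu=w-2$, are distinct. For $\lambda(P)=P^\nu\lambda_{Q_\pi}(P)$ we have
$$P^{w-2}\lambda(P)^{-2}=P^\kappa\lambda_{Q_\pi}(P)^{-2},$$
so $\lambda$ determines $\kappa$ and $\pi$. Theorem \ref{spectrum} now follows from Teitelbaum's theorem.

Commuting operators whose systems of eigenvalues all have algebraic multiplicity one are simultaneously diagonalisable. This proves Theorem \ref{main} for $S_w$. If $M_w\neq S_w$ and $w>0$, a complement is spanned by the Eisenstein series, whose eigenvalues are $P^{w-1}$ \cite[Proposition 7.2]{Ge}. This system is new, since by property 5 every cuspidal system has $2v(\lambda(\theta))<w-2$. The case $w=0$ is trivial.\CVD

\subsection{A numerical example.}

Take $q=3$ and $w=24$, so that $\dim S_w=6$. There is one track. For $\kappa=22$ the initial events are at $1,3,9$, with multiplicities $1,1,2$. The table lists all the paths.
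\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
factor & successive states & $Q_\pi$ & eigenvalue of $T_P$\\
\hline
$L_{22}$ & $0,1,2,1,2$ (a crossing, $x^\sharp=13$) & $1$ & $1$\\
$L_{22}$ & $0,1,0,2$ (a return, two signs) & $t-\alpha_\pm$ & $P(\alpha_\pm)$\\
$L_{18}\otimes\det^2$ & $0,2$ & $1$ & $P^2$\\
$L_{12}\otimes\det^5$ & $0,1,2$ & $1$ & $P^5$\\
$L_{10}\otimes\det^6$ & $0,1,2$ & $1$ & $P^6$\\
\hline
\end{tabular}
\end{center}
Here $\alpha_\pm$ are the roots of $X^2+\theta^9X+\theta^{12}+\theta^{10}-\theta^4$. The trace of $T_\theta$ is therefore $1+\theta^2+\theta^5+\theta^6-\theta^9$. This agrees with the value $\sum_{0\leq j<11}\binom{22-j}{j}(-\theta)^j$ given by \cite[Theorem 1.1]{dV}.

\section{Solving the equations attached to a path.\label{solving}}

In this section we prove Proposition \ref{existence}. The abscissa $x$ will be the valuation of $t$. We solve the equations at leading order on each circle $v(t)=x$, and then apply Hensel's lemma.

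\subsection{Sites.}

Fix a path and one of its tracks. For an excursion $[x_0,x_1]$ closed by a return, define its {\em switch} $x^*$ by $\int_{x_0}^{x^*}c=\int_{x^*}^{x_1}c$. The {\em sites} of the track are its events and its switches. A switch which is not an event has multiplicity $k=0$.

Let $b(x)$ be $1$ plus the number of crossings of the track beyond $x$. Put
$$a(x)=pb(x)-c(x),$$
except on the intervals $(x^*,x_1)$, where we put $a(x)=pb(x)+c(x)$. Thus $a=pb(0)$ near $0$, and $a=1$ for large $x$. At a site, let $a_-$ and $a_+$ be the values of $a$ just before and just after it. Let $b$ be the value of $b(x)$ just after it. Define $n$ by $a_-=a_++k-2n$. There are three types of sites.
\begin{itemize}
\item[(I)] Departures, returns and crossings. Here $a_-=pb+d$ and $a_+=pb-d'$, with $d,d'\geq0$ and $d+d'+2n=k$.
\item[(II)] Continuations which are not switches. Here $a_-\equiv-d$ and $a_+\equiv-d'$ modulo $p$, and $2n=k+d-d'$. The pair $(d,d')$ is $(c,c')$ or $(p-c,p-c')$.
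\item[(III)] Switches. Here $a_-=pb-d$, $a_+=pb+d'$ and $2n=k+d+d'$, with $(d,d')=(c,c')$.
\end{itemize}
In types II and III we have $|d-d'|\leq k<d+d'<2p-k$. In all cases $n$ is an integer with $0\leq n<p$.

\subsection{The local equations.}

Given a site and $\zeta\neq0$, consider
$$\omega=\frac{Y^{a_+}(Y-\zeta)^k}{\sQ(Y)^2}\,\frac{dY}Y,$$
where $\sQ$ is monic of degree $n$ and $\sQ(0)\neq0$. The {\em local equation} is the condition
\begin{equation}\label{local}
\omega-d\Big(\frac\sZ\sQ\Big)-\varepsilon\,\frac{Y^{pb+n-1}}{\sQ}\,dY\quad\text{is regular at the roots of }\sQ.
\end{equation}
Here $\deg\sZ<n$, and $\varepsilon=0$ unless the site is a switch. After multiplication by $\sQ^2$ it is a congruence modulo $\sQ^2$, that is, a system of $2n$ equations. In types I and II the $2n$ unknowns are the coefficients of $\sQ$ and $\sZ$. In type III we prescribe $\sQ(0)=\gamma\neq0$, and $\varepsilon$ is an unknown instead.

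\begin{Lemma}\label{locallemma}
For all $\zeta,\gamma\in\Fb^\times$, the local equation has a solution over $\Fb$ with invertible Jacobian and with $\sZ$ prime to $\sQ$. In type I, the coefficient of $Y^{pb}dY/Y$ in the expansion of $\omega$ at $0$ is non-zero.
\end{Lemma}

\noindent\emph{Proof.} By scaling we may take $\zeta=1$. Put $B=(a_+-1)(Y-1)+kY$, and consider the equation
\begin{equation}\label{ode}
Y(Y-1)\sQ''-B\sQ'+n(n+a_-)\sQ=0.
\end{equation}
For $\sQ=\sum_{i\leq n}\sQ_iY^i$ it reads
\begin{equation}\label{rec}
(i-n)(i-n-a_-)\sQ_i=(i+1)(i+1-a_+)\sQ_{i+1},\qquad 0\leq i<n.
\end{equation}
The exponents of (\ref{ode}) at $1$ are $0$ and $k+1$. Hence a non-zero solution of degree $\leq k$ does not vanish at $1$.

\medskip\noindent\emph{Existence in types I and II.} The inequalities above show that no factor in (\ref{rec}) vanishes modulo $p$, and that $n\leq k$. So there is a unique monic solution, and it vanishes neither at $0$ nor at $1$. Its roots are simple, since $n<p$. Equation (\ref{ode}) says that $\omega$ has no residue at these roots. This gives $\sZ$, which is prime to $\sQ$.

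\medskip\noindent\emph{Existence in type III.} The left factor of (\ref{rec}) vanishes only for $i=n-d$, and the right factor only for $i=d'-1$. Moreover $0\leq n-d<d'\leq n$. So the monic solutions are $\sQ=F_1+\gamma F_2$, where $F_1$ is monic of degree $n$ and has order $d'$ at $0$, while $F_2(0)=1$ and $\deg F_2=n-d\leq k$.

The Wronskian $F=F_1'F_2-F_1F_2'$ satisfies $Y(Y-1)F'=BF$, so its order at $1$ is at least $k$. Its order at $0$ is $d'-1$, and its degree is at most $k+d'-1$. Hence it is a non-zero multiple of $Y^{d'-1}(Y-1)^k$. Thus $\omega$ is a constant multiple of $d(Y^{pb}F_2/\sQ)$, and (\ref{local}) holds with $\varepsilon=0$. As $F_2$ vanishes neither at $0$ nor at $1$, it is prime to $F_1$. So $\sZ$ is prime to $\sQ$.

\medskip\noindent\emph{The Jacobian.} Take a solution over the dual numbers which deforms the given one. We show that the deformation is trivial. In type III the form $Y^{-pb}\omega$ is regular at $0$ and $\infty$. By (\ref{local}) the sum of its other residues is $\varepsilon$. So $\varepsilon=0$ in all types.

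Put $N=Y^{a_+-1}(Y-1)^k$. From $N\equiv\sZ'\sQ-\sZ\sQ'\pmod{\sQ^2}$ we get $N\equiv-\sZ\sQ'$ and $N'\equiv-\sZ\sQ''$ modulo $\sQ$. Now $Y(Y-1)N'=BN$, and $\sZ$ is invertible modulo $\sQ$. So $\sQ$ divides $Y(Y-1)\sQ''-B\sQ'$, and comparing leading terms gives (\ref{ode}). By (\ref{rec}), $\sQ$ is not deformed. The variation $\delta\sZ$ of $\sZ$ then satisfies $(\delta\sZ/\sQ)'=0$. As $\deg\delta\sZ<n<p$, it is zero.

\medskip\noindent\emph{The coefficient in type I.} Suppose that it vanishes. Then $Y^{-pb}\omega$ has no residue at all. Since $d,d'<p$, partial fractions give $Y^{-pb}\omega=d\phi$, where $\phi$ is a non-constant rational function of degree at most $d+d'+n\leq k$. The order of $\phi-\phi(1)$ at $1$ is at most $k<p$. So $d\phi$ has order less than $k$ at $1$, a contradiction.\CVD

\subsection{Proof of Proposition \ref{existence}.}

Let $\varpi$ be a root of $\theta$ such that $\theta^{x_s}$ is a power of $\varpi$ for every site $s$, where $x_s$ is the abscissa. For each site we introduce unknowns $\sQ_s,\sZ_s$, and also $\varepsilon_s$ if $s$ is a switch. We introduce an unknown $\zeta_s$ for each created event, and put $\zeta_s=1$ at the other sites. We look for integral values of the unknowns, with all $\zeta_s$ and $\sQ_s(0)$ units. Define
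$$Q_\sigma=\prod_s\theta^{n_sx_s}\sQ_s(t/\theta^{x_s}),\qquad r_\sigma=\prod_{s\text{ created}}(t-\zeta_s\theta^{x_s}),\qquad\omega_\sigma=\frac{W_\sigma r_\sigma}{Q_\sigma^2}\,dt,$$
where the products are over sites of the track $\sigma$.

Put $F(x)=\int_0^xa$. At a site $s$, in the variable $Y=t/\theta^{x_s}$, we have
$$\omega_\sigma=\theta^{F(x_s)}\,\Pi_s\,H_s\,\frac{Y^{a_+}(Y-\zeta_s)^{k}}{\sQ_s^2}\,\frac{dY}{Y},\qquad\Pi_s=\prod_{s'<s}\frac{(-\zeta_{s'})^{k_{s'}}}{\sQ_{s'}(0)^2}.$$
Here $s'$ runs through the earlier sites of the same track. The factor $H_s$ is a power series in $\varpi$ with constant term $1$. Its coefficients are polynomials in $Y^{\pm1}$, in the unknowns, and in the inverses of the $\zeta_{s'}$ and $\sQ_{s'}(0)$.

For $s$ of type I, let $\ell_s$ be the coefficient of $t^{pb}dt/t$ in the Laurent expansion of $\omega_\sigma$ for $v(t)$ slightly larger than $x_s$. Then
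\begin{equation}\label{ell}
\ell_s=\theta^{F(x_s)-pbx_s}\big(\Pi_s\ell_s^0+O(\varpi)\big),
\end{equation}
where $\ell_s^0$ is the coefficient considered in Lemma \ref{locallemma}. The function $F(x)-pb(x)x$ is constant outside the excursions. Its total change over an excursion closed by a return is zero, by the choice of $x^*$. Over an excursion closed by a crossing it increases by $x^\sharp$. Hence the exponent in (\ref{ell}) is the sum of the $x^\sharp$ over the crossings of the track up to and including $s$.

We impose three kinds of equations.
\begin{itemize}
\item[(A)] At each site, the local equation (\ref{local}), with $H_s\omega$ in place of $\omega$.
\item[(B)] For each excursion opened at $s_0$ and closed by a return at $s_1$, the equation $\ell_{s_0}=\ell_{s_1}$.
\item[(C)] For each crossing $s$ of the track $\sigma$, the equality of $\ell_s$ with the coefficient of $t^{b-1}$ in $r_{\sigma+1}$.
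\end{itemize}
There are as many equations as unknowns. By Lemma \ref{collisions}, the $x^\sharp$ of a track increase with the crossings. So the coefficient in (C) is $(1+O(\varpi))\prod(-\zeta\theta^{x^\sharp})$, the product being over the events created by the crossings up to $s$. Thus both sides of (B), and both sides of (C), carry the same power of $\theta$. We divide by that power.

Modulo $\varpi$ the system is block triangular. To see this, go through the events of all the tracks in increasing order. When an event is reached, its $\zeta_s$ is already known.
\begin{itemize}
\item At a site of type I or II, solve (A) by Lemma \ref{locallemma}. In type I this gives $\ell_s^0\neq0$.
\item At a return, the only unknown left in (B) is the value $\gamma=\sQ_{s^*}(0)$ at the switch $s^*$. It enters through $\Pi_{s_1}/\Pi_{s_0}$, and (B) says that $\gamma^2$ is a known non-zero element. As $p$ is odd there are two simple roots, which we assign to the two signs. Then solve (A) at $s^*$.
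\item At a crossing, (C) is linear in the $\zeta$ of the created event, and gives it a non-zero value.
\end{itemize}
Every diagonal block has invertible Jacobian. By Hensel's lemma the solution lifts to $\Fb[[\varpi]]$. The equations are rational in the unknowns with coefficients algebraic over $K$, since each $\ell_s$ is a sum of residues. So the solution is algebraic over $K$, and property 2 holds.

In (B), the difference $\ell_{s_0}-\ell_{s_1}$ is the sum of the residues of $t^{-pb}\omega_\sigma$ at the poles with $x_0<v(t)\leq x_1$. By (A) only the switch contributes, and it gives a non-zero multiple of $\varepsilon_{s^*}$. Hence all the $\varepsilon_s$ vanish. So $\omega_\sigma$ is the sum of a polynomial differential and of $d(Z/Q_\sigma)$ for some $Z$ of degree $<\deg Q_\sigma$. In particular, the coefficient of $t^{pb}dt/t$ in $\omega_\sigma$ is the same on every annulus. At infinity $\omega_\sigma$ begins with $t^{pb(0)}dt/t$, and $b(0)=\deg r_{\sigma+1}+1$. So (C) gives $\cC\omega_\sigma=r_{\sigma+1}dt$. A polynomial differential killed by $\cC$ is exact, and property 1 follows.

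Since $\sZ_s$ is prime to $\sQ_s$, a root of $\sQ_s$ of multiplicity $m<p$ is a pole of $\omega_\sigma$ of exact order $m+1$. Thus $k-2m=-m-1$, which is property 3.

The Newton polygons of $W_\sigma r_\sigma$ and $Q_\sigma$ determine the functions $a$. These determine the moves one after the other, apart from the signs. The signs are read from the values $\sQ_{s^*}(0)$. This is property 4.

Finally, let $x_0$ be the beginning of the last excursion of a track, which is never closed. For large $x$ we have $F(x)=x+\sum(k_s-2n_s)x_s$, and also $F(x)-px=\sum x^\sharp-\int_{x_0}^xc$. Therefore
$$\sum(k_s-2n_s)x_s-\sum x^\sharp\geq(p-1)x_0>0.$$
Summing over the tracks gives $\kappa-2v(Q_\pi(0))>0$, which is property 5.\CVD

\section{Modular tools.\label{tools}}

Here we prove Theorem \ref{modularity}. Put $r=U_e$, $j=\deg r$ and $N=\deg Q$. The degrees in the chain give
\begin{equation}\label{degrees}
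\kappa=\deg W=2N+(q-1)(j+1).
\end{equation}

\subsection{Generic chains.}

Call a chain {\em generic} if it satisfies the following conditions.
\begin{itemize}
\item All the $U_\sigma$ and $Q_\sigma$ have simple roots.
\item Each $Q_\sigma$ is prime to $U_\sigma$ and to $U_{\sigma+1}(t^p)$.
\item The $Q_\sigma(t^{p^\sigma})$ are prime to each other and to $U_0$.
\end{itemize}
Fix all the degrees. The coefficients of $r$, of the $Q_\sigma$, and of the polynomials $Z_\sigma$ of (\ref{step}) are coordinates on an affine space over $\Fb$, and they determine the $U_\sigma$. Let $\mathcal Z$ be the subvariety defined by the $j$ equations expressing that $r$ divides $U_0$.

\begin{Lemma}\label{generic}
The variety $\mathcal Z$ is irreducible, and the generic chains form a dense open subset.
\end{Lemma}

\noindent\emph{Proof.} Every component has codimension at most $j$. By (\ref{degrees}), the allowed degree $\kappa+j-\deg Q_0$ of $Z_0$ is at least $3j+2$. So the $2$-jets of $Z_0$ at any $j+1$ points are independent.

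Suppose that $r$ has $l$ distinct roots, so that it depends on $l$ parameters. Let $y$ be one of them. If $Q_0(y)\neq0$, the condition $r\mid U_0$ prescribes the first derivative of $Z_0/Q_0$ at $y$. If the root is multiple, it also prescribes the second derivative. If $Q_0(y)=0$, we have this condition together with $Z_0(y)Q_0'(y)=0$. Thus each root imposes at least one condition on $(Q_0,Z_0)$, and at least two if it is multiple or is a root of $Q_0$. So the part of $\mathcal Z$ where such a root exists has codimension more than $j$, and contains no component.

The rest of $\mathcal Z$ is a bundle of affine spaces, with fibre coordinate $Z_0$, over an open set in the space of the other coordinates. Hence $\mathcal Z$ is irreducible.

The same count of jets shows that a multiple root of some $U_\sigma$ is a further condition. So is the vanishing of $U_\sigma$ at a root of $Q_\sigma$, or of $U_0$ at a root of $Q$. The remaining requirements concern free coordinates only.\CVD

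\subsection{An intertwining map.}

Let $\Bbbk$ be a field containing $\FF_q$ and the roots of all the polynomials involved. If $U$ has simple roots $z$, we identify $V_U$ with the algebra $\cA_U=\Bbbk[f_z]/(f_z^2)$. The unit is $\bigotimes\binom10$, and multiplication by $f_z$ changes the factor at $z$ from $\binom10$ to $\binom01$. A matrix $\gamma(t)$ acts as $\bigotimes\gamma(z)$.

The maximal ideal $I$ of $\cA_U$ has divided powers $\phi\mapsto\phi^{(m)}$, with $f_z^{(m)}=0$ for $m\geq2$. We recall that $\phi^p=0$ and $(\phi^{(p)})^{(m)}=\phi^{(pm)}$ for $\phi\in I$. Put
$$f_U=\sum_zf_z,\qquad f_U(y)=\sum_z\frac{f_z}{y-z},\qquad M_x(\xi)=\begin{pmatrix}\xi&t-x\\1&0\end{pmatrix}.$$

\begin{Lemma}\label{iota}
Let $U\xrightarrow QR$ be a step in which $U,Q,R$ have simple roots, and $Q$ is prime to $U$ and to $R(t^p)$. Put $n=\deg Q$ and $\omega=U(y)Q(y)^{-2}dy$. There is a linear map $\iota:V_R\to V_U$, sending degree $l$ to degree $n+pl$, such that $\iota(1)=\prod_{Q(\alpha)=0}f_U(\alpha)$ and, for all $v\in V_R$ and $m\geq0$,
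\begin{align}
\iota\big(R(y)f_R(y)^{(m)}v\big)\,dy&=\cC\big(f_U(y)^{(pm)}\omega\big)\,\iota(v),\label{currents}\\
\cC\big(M_x(\xi)\iota(v)\,d\xi\big)&=Q(x)\,\iota\big(M_{x^p}(\xi)v\big)\,d\xi.\label{intertwine}
\end{align}
In (\ref{intertwine}), $\cC$ acts in the variable $\xi$, and $x$ is a constant.
\end{Lemma}

\noindent\emph{Proof.} We drop the index $U$ from $f$. Put $B_m=\cC(f(y)^{(pm)}\omega)/\cC\omega$.

\medskip\noindent\emph{First step: $B_m=B_1^{(m)}$.} Let $y_1,y_2$ be elements of a commutative algebra with $(y_1-y_2)^p=0$, at which $f(y)$ is defined. Write $f(y_1)=f(y_2)+(y_1-y_2)\phi$ with $\phi\in I$. Then
$$f(y_1)^{(p)}-f(y_2)^{(p)}=\sum_{i=1}^{p-1}(y_1-y_2)^i\phi^{(i)}f(y_2)^{(p-i)}.$$
This element lies in $f(y_2)I$. Its square is zero, because each term of the square contains $(y_1-y_2)^p$ or $f(y_2)^p$.

The map $F\mapsto\cC(F\omega)/\cC\omega$ may be viewed as a $\Bbbk(y^p)$-linear form $\mathbb E$ on $\Bbbk(y)$, with $\mathbb E(1)=1$. Extend the scalars by a $p$-th root $y_0$ of $y^p$, and write $f(y)^{(p)}=\phi_0+D(y)$ with $\phi_0=f(y_0)^{(p)}$. For two independent copies $y_1,y_2$ of $y$, the elements $D(y_1)$, $D(y_2)$ and their difference have square zero. Since $p$ is odd, $D(y_1)D(y_2)=0$. Hence $(\mathbb ED)^2=0$.

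Both $D$ and $\mathbb ED$ lie in $f(y_0)I$, so their divided powers of order $\geq p$ vanish. Being of square zero, they have vanishing divided powers of every order $\geq2$. Therefore
$$B_m=\mathbb E\big((\phi_0+D)^{(m)}\big)=\phi_0^{(m)}+\phi_0^{(m-1)}\mathbb ED=(\phi_0+\mathbb ED)^{(m)}=B_1^{(m)}.$$

\medskip\noindent\emph{Second step: definition of $\iota$.} Let $J$ be the ideal generated by the $f(\alpha)^{p-1}$, for $\alpha$ a root of $Q$. The ideal $JI$ is stable under divided powers and annihilates $\prod f(\alpha)$.

The product $U(y)f(y)^{(pm)}$ is a polynomial in $y$. So $B_m$ has poles only at the roots $\beta$ of $R$, where they are at most simple, and at the points $\alpha^p$. At infinity, $B_m=f^{(pm)}y^{-m}+O(y^{-m-1})$. The form $\omega$ has a double pole without residue at $\alpha$. Hence the pole of $B_1$ at $\alpha^p$ is at most simple, and its residue is a multiple of $f(\alpha)^{(p-1)}f'(\alpha)\in JI$. Writing $\phi_\beta$ for the residue of $B_1$ at $\beta$, we obtain
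$$B_1\equiv\sum_\beta\frac{\phi_\beta}{y-\beta}\pmod{JI}.$$
As $B_1^{(m)}=B_m$ has at most a simple pole at $\beta$, we have $\phi_\beta^{(m)}=0$ for $m\geq2$. So $f_\beta\mapsto\phi_\beta$ defines an algebra homomorphism $\varphi:\cA_R\to\cA_U$, and $\varphi(f_R(y)^{(m)})\equiv B_m$ modulo $JI$. The map $\iota(v)=\varphi(v)\prod f(\alpha)$ satisfies (\ref{currents}). Letting $y\to\infty$ gives
\begin{equation}\label{lower}
f^{(pm)}\iota(v)=\iota(f_R^{(m)}v).
\end{equation}

\medskip\noindent\emph{Third step: proof of (\ref{intertwine}).} We have $M_x(\xi)=\mathsf s\,\mathsf n(\xi)\,\delta_x$, with $\mathsf s=\sm0110$, $\mathsf n(\xi)=\sm10\xi1$ and $\delta_x=\diag(1,t-x)$.

The matrix $\delta_x$ acts as the algebra endomorphism $f_z\mapsto(z-x)f_z$, which sends $f(y)$ to $(y-x)f(y)-f$. Modulo $f\cA_U$, it multiplies $f(\alpha)$ by $\alpha-x$, and it sends $B_1$ to $(y-x^p)B_1-f^{(p)}$. So it multiplies $\phi_\beta$ by $\beta-x^p$, and
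$$\delta_x\iota(v)\equiv(-1)^nQ(x)\,\iota(\delta_{x^p}v)\pmod{f\cA_U}.$$

Next, $\mathsf n(\xi)$ acts as multiplication by $\sum\xi^mf^{(m)}$. So $\cC(\mathsf n(\xi)d\xi)=f^{(p-1)}\sum\xi^mf^{(pm)}d\xi$, and this operator kills $f\cA_U$. With (\ref{lower}) we get
$$\cC\big(\mathsf n(\xi)\delta_x\iota(v)\,d\xi\big)=(-1)^nQ(x)\,f^{(p-1)}\iota\big(\mathsf n(\xi)\delta_{x^p}v\big)\,d\xi.$$

It remains to apply $\mathsf s$. Let $v_0$ be a highest weight vector of $L_{p-1}$, and let $V_R^F$ be the Frobenius twist of the $\GL_2$-module $V_R$. Consider the map
$$\det{}^n\otimes L_{p-1}\otimes V_R^F\to V_U,\qquad f^{(i)}v_0\otimes v\mapsto f^{(i)}\iota(v)\quad(0\leq i<p).$$
It commutes with the diagonal torus, by the degrees, and with the $\mathsf n(\xi)$, by (\ref{lower}). A linear map between rational $\GL_2$-modules which commutes with a Borel subgroup is equivariant. Hence $\mathsf sf^{(p-1)}\iota(v)=(-1)^n\iota(\mathsf sv)$, and (\ref{intertwine}) follows.\CVD

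Now take a generic chain, and compose the maps $\iota_\sigma$ of its $e$ steps. We obtain
$$\iota=\iota_0\cdots\iota_{e-1}:V_r\to V_{U_0}=V_W\otimes V_r,$$
which sends degree $l$ to degree $N+ql$. For a matrix $\gamma(t)$, let $\Tr(\gamma\iota)\in V_W$ be the partial trace over $V_r$ of $(1\otimes\gamma)\circ\iota$. Put $F_x(\xi)=\Tr(M_x(\xi)\iota)$, a polynomial in $x$ and $\xi$. Iterating (\ref{intertwine}) and taking the trace gives
\begin{equation}\label{eigen}
\cC^e\big(M_x(\xi)F_x(\xi)\,d\xi\big)=Q(x)\,F_{x^q}(\xi)\,d\xi.
\end{equation}

\begin{Lemma}\label{nonzero}
The coefficient of $\xi^j$ in $F_x(\xi)$ is a non-zero vector, independent of $x$.
\end{Lemma}

\noindent\emph{Proof.} This coefficient is the image of $\iota(1)$ in $\cA_W$, obtained by setting $f_\beta=0$ at the roots of $r$. Put $\omega^{[\sigma]}=U_0(y)\prod_{i<\sigma}Q_i(y^{p^i})^{-2}dy$, so that $\cC^\sigma\omega^{[\sigma]}=U_\sigma dy$. Iterating (\ref{currents}), we find that the coefficient is
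$$\prod_{\sigma=0}^{e-1}\ \prod_{Q_\sigma(\alpha)=0}H_\sigma(\alpha),\qquad
H_\sigma=\frac{\cC^\sigma\big(f_W(y)^{(p^\sigma)}\omega^{[\sigma]}\big)}{\cC^\sigma\omega^{[\sigma]}}.$$
Let $y_\alpha=\alpha^{1/p^\sigma}$. Then $H_\sigma(\alpha)$ is a linear combination of the Taylor coefficients of order $<p^\sigma$ of $f_W(y)^{(p^\sigma)}$ at $y_\alpha$. The one of order $0$ has coefficient $1$.

Consider the free divided power algebra on the space $Q^{-1}\Bbbk[t]_{<N}$. Its elements of degree $m$ are symmetric functions $\phi(x_1,\ldots,x_m)$. It maps to $\cA_W$ by
$$\phi\longmapsto\sum_{i_1<\cdots<i_m}\phi(t_{i_1},\ldots,t_{i_m})f_{t_{i_1}}\cdots f_{t_{i_m}}.$$
The space $Q^{-1}\Bbbk[t]_{<N}$ is the direct sum of the spaces $\mathcal P_\alpha$ spanned by the $(y_\alpha-t)^{-i}$, $1\leq i\leq p^\sigma$. The element $H_\sigma(\alpha)$ is the image of an element of the divided power algebra of $\mathcal P_\alpha$. The latter is non-zero, because it contains $((y_\alpha-t)^{-1})^{(p^\sigma)}$ with coefficient $1$. So the product of these lifts is non-zero.

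This product has the form $\Pi(x_1,\ldots,x_N)/\prod Q(x_i)$, where $\Pi\neq0$ has degree $<N$ in each variable. The polynomial $\Pi\cdot\prod_{i<i'}(x_i-x_{i'})$ has degree at most $2N-2$ in each variable, and $2N-2<\kappa$ by (\ref{degrees}). So it does not vanish on all of $\{t_1,\ldots,t_\kappa\}^N$. Hence the image in $\cA_W$ is non-zero.\CVD

\subsection{A vectorial cusp form.}

We use Pellarin's normalised Anderson generating functions $\bd_1,\bd_2$, that is, the functions $\widetilde\pi s_{\mathrm{Car}}^{-1}\boldsymbol s_i$ of \cite[Section 2]{Pel}. They are holomorphic on $\Omega$, with values in the Tate algebra in $t$. Let $\tau$ be the $q$-th power map on coefficients, with $t$ fixed, and put
$$\Psi=\begin{pmatrix}\bd_1&(t-\theta)\tau\bd_1\\\bd_2&(t-\theta)\tau\bd_2\end{pmatrix},\qquad\Theta=\begin{pmatrix}g&t-\theta\\\Delta&0\end{pmatrix},\qquad\Lambda_\rho=\diag(\rho,\rho^q).$$
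By that reference, $\Psi$ is invertible, $\Psi=\tau(\Psi)\Theta$, and $\bd_2\in A[t][[u]]$. Moreover $\Psi(\gamma z)=\gamma(t)\Psi(z)\Lambda_{cz+d}^{-1}$ for $\gamma=\sm abcd\in\Gamma$.

\begin{Proposition}\label{finite}
For a generic chain over $\Fb$, there is a system of eigenvalues $\lambda$ of $\cS(V_W)$ such that, for every $P$, either $\lambda(P)=\lambda_Q(P)$ or $\lambda(P)=0$.
\end{Proposition}

\noindent\emph{Proof.} Take for $\Bbbk$ a finite field containing all the roots, and all the eigenvalues of the finite Hecke algebra of $\cS(V_W)$. We use coefficients in $C\otimes_{\FF_q}\Bbbk$, which is a finite product of copies of $C$. Here $\theta$ lies in the first factor, and $\tau$ acts trivially on the second. Define a holomorphic differential on $\Omega$, with values in $C\otimes_{\FF_q}V_W$, by
$$\eta=h^{N+1}\,\Psi\,\Tr(\Theta\iota)\,\frac{du}{u^2}.$$
We recall that $du/u^2$ is a constant multiple of $dz$.

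\medskip\noindent\emph{Automorphy.} Put $\ell=q-1+(q+1)N$. The degrees give $\Lambda_\rho\iota=\rho^\ell\iota\Lambda_{\rho^q}$. Hence, for any matrix $M$,
\begin{equation}\label{torus}
\Tr(\Lambda_{\rho^q}M\Lambda_\rho^{-1}\iota)=\rho^{-\ell}\Lambda_\rho\Tr(M\iota).
\end{equation}
With $\rho=cz+d$ we have $\Theta(\gamma z)=\Lambda_{\rho^q}\Theta(z)\Lambda_\rho^{-1}$, and $h^{N+1}dz$ is multiplied by $\rho^\ell$. So $\gamma^*\eta=\gamma\eta$ for $\gamma\in\Gamma$.

\medskip\noindent\emph{The Cartier equation.} Choose locally $\rho$ with $\rho^{q^2-1}=\Delta$, and put $\xi=g\rho^{1-q}$. Then $\Theta=\Lambda_{\rho^q}M_\theta(\xi)\Lambda_\rho^{-1}$, so that $\Psi\Lambda_\rho=\tau(\Psi\Lambda_\rho)M_\theta(\xi)$. Let $E$ be Gekeler's false Eisenstein series and $D_1=u^2d/du$. The formulas $D_1g=-Eg-h$ and $D_1\Delta=-E\Delta$ (see \cite{BP}) give $d\xi=-\rho^{1-q}h\,du/u^2$. By (\ref{torus}),
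$$\eta=-\epsilon^N\,\Psi\Lambda_\rho\,F_\theta(\xi)\,d\xi,\qquad\epsilon=h\rho^{-q-1},$$
where $\epsilon$ is a constant with $\epsilon^q=-\epsilon$. In particular $\eta\neq0$, by Lemma \ref{nonzero}.

Let $\mathcal K$ be the $e$-th power of the usual semilinear Cartier operator, extended $\Bbbk$-linearly. It does not depend on the coordinate, and $\mathcal K(\tau(F)\omega)=F\mathcal K\omega$. Put $Q^*=(-1)^NQ$. Equation (\ref{eigen}) gives
\begin{equation}\label{cartier}
\mathcal K\eta=Q^*(\theta^{1/q})\,\eta.
\end{equation}

\medskip\noindent\emph{Cuspidality.} The components of $\eta$ are invariant under a principal congruence subgroup. Expand one of them as $\sum_{m\in\ZZ}a_m\upsilon^m\,d\upsilon/\upsilon$ in a parameter $\upsilon$ at infinity for that subgroup. By (\ref{cartier}),
\begin{equation}\label{coeffs}
a_{qm}=Q^*(\theta)\,\tau(a_m).
\end{equation}
If $a_m\neq0$ for some $m<0$, then $|a_{q^im}|\geq\delta^{q^i}$ for some $\delta>0$ and all $i$. This contradicts convergence on a punctured disc. So the pole is at most simple. By automorphy the same holds at every cusp, and the components of $\eta$ are cusp forms of weight $2$.

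By Teitelbaum's theorem, the residue map embeds the space of such equivariant forms in $C\otimes_{\FF_q}\cS(V_W)$. It commutes with the operators $T_P\eta=\sum_\beta(P\beta^{-1})\beta^*\eta$. These operators commute with $\mathcal K$. So the Hecke module generated by $\eta$ over $\Bbbk$ is finite, and its elements satisfy (\ref{cartier}). It contains an eigenvector $\eta'$, whose system $\lambda$ occurs in $\cS(V_W)$.

\medskip\noindent\emph{The eigenvalues.} Let $\eta_0$ denote the component of an equivariant form given by the covector $\bigotimes(0,1)$. The translates $\bigotimes(b(t_i),1)$, $b\in A$, of this covector span the dual of $V_W$. Indeed, the maps $b\mapsto\prod_{i\in I}b(t_i)$, for $I\subset\{1,\ldots,\kappa\}$, are distinct characters of the multiplicative monoid of $A$: on each residue field they are powers whose exponents have digits $0$ or $1$ in base $q$. So $\eta'_0\neq0$.

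By the definition of $\eta$, we have $\eta_0=\sum_{m\geq0}a_mu^m\,du/u$ with $a_m\in\Bbbk[\theta]$. The operator $T_P$ acts on this component as $\prod P(t_i)$ times the pull-back by $z\mapsto Pz$, plus the sum of the pull-backs by the maps $z\mapsto(z+b)/P$. The first term sends $u^mdu/u$ into $PA[[u]]\,du/u$. Let $\phi_P\in A[X]$ be the Carlitz polynomial of $P$. By the formulas for Goss polynomials \cite[Sections 3 and 7]{Ge}, the second term sends $u^mdu/u$ to
$$\sum_{m'\geq0}\big(\text{coefficient of }X^m\text{ in }\phi_P(X)^{m'}\big)\,u^{m'}\frac{du}u.$$
Now $\phi_P\equiv X^{q^d}\pmod P$, where $d=\deg P$. So $T_P$ preserves $\Bbbk[\theta][[u]]\,du/u$, and modulo $P$ it replaces $(a_m)_m$ by $(a_{q^dm})_m$.

In particular, the coefficients $a'_m$ of $\eta'_0$ lie in $\Bbbk[\theta]$. Let $x\in\Fb$ be a root of $P$, and let $\nu$ be the least order of the $a'_m$ at $\theta=x$. By (\ref{coeffs}),
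$$\lambda(P)\,a'_m(\theta)\equiv a'_m(\theta^{q^d})\prod_{i=0}^{d-1}Q^*(\theta^{q^i})\pmod{(\theta-x)^{\nu+1}}.$$
If $\nu>0$, the right-hand side has order at least $q^d\nu>\nu$, so $\lambda(P)=0$. If $\nu=0$, we get $\lambda(P)=\prod_iQ^*(x^{q^i})=\lambda_Q(P)$.\CVD

\subsection{Proof of Theorem \ref{modularity}.}

Fix a finite set $\Sigma$ of primes. For $x\in\{0,1\}$, the variety $\mathcal Z$ contains a chain in which all the $U_\sigma$ and $Q_\sigma$ are powers of $t-x$. By Lemma \ref{steinberg}, the determinant of each $T_P$ on $\cS(V_W)$ is therefore not identically zero on $\mathcal Z$.

By Lemma \ref{generic}, the generic chains for which the $T_P$, $P\in\Sigma$, are all invertible form a dense open subset of $\mathcal Z$. At its points over $\Fb$, Proposition \ref{finite} shows that the operators $T_P-\lambda_Q(P)$, $P\in\Sigma$, have a non-zero common kernel.

This is a closed condition on the finite flat cover of $\mathcal Z$ obtained by ordering the roots of $W$. So it holds at every point of $\mathcal Z$, over every algebraically closed field containing $\FF_q$. Since $\cS(V_W)$ has finite dimension and $\Sigma$ is arbitrary, all the operators $T_P-\lambda_Q(P)$ have a non-zero common kernel.\CVD

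\end{document}
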